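# The finite simple quotients of the modular group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\Omega_n^\pm(q)$ is generated by an involution and an element of order 3 for every even $n\ge 10$ and every prime power $q$. This completes the classification of the $(2,3)$-generated finite simple groups. We deduce Conder's conjecture that every non-abelian finite simple group other than $\mathrm{PSU}_3(3)$ is $(2,3)$- or $(2,5)$-generated.

## 1. Introduction

A group is *$(2,r)$-generated* if it is generated by an involution and an element of order $r$. The $(2,3)$-generated simple groups are the non-abelian simple quotients of $\mathrm{PSL}_2(\mathbb Z)$. Determining the finite ones is Problem 18.98 of the Kourovka Notebook [6].

**Previous results.** The alternating groups were settled by Miller [9], the sporadic groups by Woldar [19], and the exceptional groups by Lübeck and Malle [8]. Liebeck and Shalev [7] showed that $\mathrm{PSp}_4(2^a)$ and $\mathrm{PSp}_4(3^a)$ are not $(2,3)$-generated. They also showed that there are only finitely many other classical exceptions, without determining them.

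Pellegrini and Tamburini Bellani finished the classical groups of dimension at most 5 in [12]. Later work completed the linear, unitary and symplectic groups [10, 11, 13, 14], and the orthogonal groups of dimension 8 or of odd dimension [10, 15, 16].

This leaves $\mathrm P\Omega_n^\pm(q)$ with $n\ge10$ even. The best result for these groups is the following, restated in terms of the determinant of a Gram matrix.

**Theorem 1.1** (Pellegrini–Tamburini Bellani [16, Theorem 1.1(ii)–(iv)]). *Let $q$ be odd, and let $n$ be even with $n=12$ or $n\ge16$. If the underlying form has square determinant, then $\Omega_n^\pm(q)$ is $(2,3)$-generated.*

The cases listed as open in [16] are, for even $n\ge 10$:

- all groups with $q$ even;
- all groups with $q$ odd and non-square determinant;
- all groups with $n=10$ or $n=14$.

**New results.** We settle all of these cases.

**Theorem A.** *For every even $n\ge10$, every prime power $q$ and both signs, $\Omega_n^\pm(q)$ and $\mathrm P\Omega_n^\pm(q)$ are $(2,3)$-generated.*

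Below, $\mathrm{PSU}_n(q)$ denotes the unitary group with natural module $\mathbb F_{q^2}^n$.

**Theorem B.** *A non-abelian finite simple group is $(2,3)$-generated if and only if it is not isomorphic to one of the following:*

- *${}^2B_2(2^{2a+1})$ $(a\ge1)$, $\mathrm{PSp}_4(2^a)$ $(a\ge2)$, $\mathrm{PSp}_4(3^a)$ $(a\ge1)$;*
- *$A_6$, $A_7$, $A_8$, $M_{11}$, $M_{22}$, $M_{23}$, $\mathrm{McL}$;*
- *$\mathrm{PSL}_3(4)$, $\mathrm{PSU}_3(3)$, $\mathrm{PSU}_3(5)$, $\mathrm{PSU}_4(3)$, $\mathrm{PSU}_5(2)$, $\mathrm P\Omega_8^+(2)$, $\mathrm P\Omega_8^+(3)$.*

King [5] proved that every non-abelian finite simple group is $(2,r)$-generated for some prime $r$. In his proof, $r$ grows with the rank. The next statement was conjectured by Conder in 2015; see [1, §2.2].

**Theorem C.** *Every non-abelian finite simple group is $(2,3)$- or $(2,5)$-generated, except $\mathrm{PSU}_3(3)$, which is $(2,7)$-generated.*

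**Method.** Our generators $x,y$ act as permutations outside a subspace of bounded dimension, and a power of their commutator has small support. This idea comes from earlier constructive work, such as [17] and [16].

The new step is to show that certain reflections normalize a non-scalar normal subgroup of $\langle x,y\rangle$. We may then adjoin these reflections and apply the classification of reflection groups. The step needs as few as seven coordinates, so it works in dimension 10 and over the smallest fields.

The new arguments use no machine computation. Theorems B and C also depend on the classification of finite simple groups and on the cited papers, some of which use computers.

## 2. Tools

Let $F=\mathbb F_q$. Let $V$ be an $F$-space of even dimension $n$, with a quadratic form $Q$ whose polar form $(v,w)=Q(v+w)-Q(v)-Q(w)$ is non-degenerate. Maps act on the left. If $Q(\alpha)\neq0$, the reflection with *root* $\alpha$ is
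$$r_\alpha(v)=v-\frac{(v,\alpha)}{Q(\alpha)}\,\alpha .$$
We regard a set of roots as a graph by joining non-orthogonal roots. Except in Lemma 2.4, we assume $n\ge10$.

We use the classification of the finite irreducible linear groups generated by transvections or reflections. It is due to Kantor [3], Wagner [18], and Zalesskii and Serezhkin [20], and is summarized in [4]. For subgroups of $\mathrm O(V)$ with $n\ge10$ it gives the following.

**Theorem 2.1.** *Let $\Phi$ be a connected set of roots spanning $V$, and let $R=\langle r_\alpha:\alpha\in\Phi\rangle$. Then $R$ is absolutely irreducible, and one of the following holds.*

*(a) There are a subfield $F_0\subseteq F$ and an $F_0$-form $V_0$ of $V$, on which a non-zero multiple of $Q$ is $F_0$-valued, such that $\Omega(V_0)\le R\le \mathrm O(V_0)$.*

*(b) $R$ is $\mathrm{Sym}(n+1)$ or $\mathrm{Sym}(n+2)$ on its fully deleted permutation module. Its reflections are the transpositions.*

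*(c) $q$ is odd, and $R$ is $W(B_n)$ or $W(D_n)$, acting by signed permutations of an orthogonal basis.*

Absolute irreducibility is elementary: a non-zero invariant subspace contains every root not orthogonal to it, and hence contains $\Phi$.

Let $x,y\in \mathrm O(V)$ have orders 2 and 3, with $x$ non-scalar. Put $H=\langle x,y\rangle$. A group $G$ with $H\le G\le \mathrm O(V)$ is an *envelope* of $H$ if $H$ contains a non-scalar normal subgroup of $G$.

**Lemma 2.2.** *If an envelope of $H$ contains $\Omega=\Omega(V)$, then so does $H$.*

*Proof.* Let $J\le H$ be the normal subgroup. The group $\Omega$ is quasisimple, so if $\Omega\not\le J$ then $[J,\Omega]\le Z(\Omega)$. By the three subgroups lemma $J$ centralizes $\Omega$. Thus $J$ is scalar, a contradiction. ∎

**Lemma 2.3.** *Suppose that $r_\alpha r_\beta\in H$. Suppose also that, for each $i\in\{0,1,2\}$, the element $x$ maps one of the lines $\langle y^i\alpha\rangle,\langle y^i\beta\rangle$ to one of these two lines. Then $\langle H,r_\alpha\rangle$ is an envelope of $H$.*

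*Proof.* Call two reflections equivalent if their product lies in $H$. This is an equivalence relation, and $H$ permutes the classes by conjugation. Let $\Delta$ be the class of $r_\alpha$, and let $K$ be its stabilizer in $H$. By hypothesis $x$ fixes $\Delta$, $y\Delta$ and $y^2\Delta$. So $K$ is normal in $H$ and contains $x$.

Let $g\in K$. Then $r_\alpha\cdot gr_\alpha g^{-1}\in H$, so $g'=r_\alpha gr_\alpha\in H$. Moreover
$$g'r_\alpha g'^{-1}\cdot r_\alpha=r_\alpha\cdot gr_\alpha g^{-1}\in H,$$
so $g'\in K$. Hence $r_\alpha$ normalizes $K$. ∎

**Lemma 2.4.** *Let each of $\mathcal A,\mathcal B$ be a linearly independent set of pairwise orthogonal roots. Put $g=\prod_{a\in\mathcal A}r_a$, $g'=\prod_{b\in\mathcal B}r_b$ and $h=gg'$. Define a matrix $N$ indexed by $\mathcal B$ by*
$$N_{bb'}=\sum_{a\in\mathcal A}\frac{(b,a)(a,b')}{Q(b)Q(a)}.$$

*(i) If $\zeta\ne\pm1$ is an eigenvalue of $h$, then $2+\zeta+\zeta^{-1}$ is an eigenvalue of $N$. Every eigenvalue of $N$ equals $2+\zeta+\zeta^{-1}$ for some eigenvalue $\zeta$ of $h$.*

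*(ii) Suppose that $q$ is even, that $N$ is invertible, and that each eigenvalue of $N$ has multiplicity at most 2. Then the order of $h$ is not divisible by 4.*

*Proof.* The operator $T=2+h+h^{-1}$ commutes with $g$ and $g'$. On $B=\langle\mathcal B\rangle=(1-g')V$ it agrees with $(1-g')(1-g)$, whose matrix is $N$. If $v$ is an eigenvector of $h$ for $\zeta\neq\pm1$, then $v-g'v$ is an eigenvector of $T$ in $B$, after extending scalars. This gives (i).

In (ii), the spaces $B$ and $(1+g)B$ are totally isotropic. They are paired non-degenerately, because $N$ is invertible. So their sum $V_1$ is non-degenerate, and it is invariant under $g$ and $g'$. On $V_1^\perp$ we have $h=g$.

On $V_1$ we have $f(T)^2=0$ for a squarefree polynomial $f$ with $f(0)\ne0$. The polynomial $X^{\deg f}f(X+X^{-1})$ is then squarefree too. So $h^2$ is semisimple on $V_1$, and has odd order there. ∎

## 3. The tail

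Let $m\ge7$ be odd, and write $m=3s+\ell$ with $\ell\in\{0,1,2\}$. On the *tail* $\{1,\dots,m\}$ define
$$y_0=\prod_{i=1}^{s}(3i-2,\ 3i-1,\ 3i),\qquad x_0=\tau_\ell\prod_{i=1}^{s-1}(3i-1,\ 3i+1),$$
where
$$\tau_0=1,\qquad \tau_1=(3s-1,\ 3s+1),\qquad \tau_2=(3s-1,\ 3s+1)(3s,\ 3s+2).$$
The group $\langle x_0,y_0\rangle$ is transitive. The permutation $x_0$ fixes 1. It is even, since $s-1+\ell\equiv m-1\pmod 2$.

Put $x_0'=y_0x_0y_0^{-1}$. The cycles of $x_0x_0'$ have the following supports, each invariant under both $x_0$ and $x_0'$:

- $\{1\}$ and $\{2,4\}$, and also $\{3s\}$ if $\ell=0$;
- the triples $\{3i,3i+2,3i+4\}$, where $1\le i\le s-2$ if $\ell\le1$, and $1\le i\le s-3$ if $\ell=2$;
- one further set $Z$, of size $2^{\ell+1}$.

The table gives $Z$, together with a point $j\in Z$ fixed by $x_0$.

| $\ell$ | $Z$ | $j$ |
|---|---|---|
| 0 | $\{3s-3,\ 3s-1\}$ | $3s-1$ |
| 1 | $\{3s-3,\ 3s-1,\ 3s,\ 3s+1\}$ | $3s$ |
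| 2 | $\{3s-6\}\cup\{3s-4,\dots,3s+2\}$ | $3s-3$ |

We have $y_0(j)\notin Z\cup\{1,2\}$. Also $y_0(j)=4$ exactly when $m\in\{7,11\}$.

When $q$ is odd, we work with signed permutations of vectors $e_1,\dots,e_m$, and $\delta_p$ denotes the sign change at $p$. When $q$ is even, all signs are to be ignored. Let $\pi$ agree with $\delta_jx_0x_0'$ on $Z$ and act trivially elsewhere. Its order divides 16.

Now let $\ell\in\{1,2\}$. Let $E$ consist of the last 7 points if $\ell=1$, and the last 11 points if $\ell=2$. For the rest of this section only, renumber $E$ as $1,2,\dots$, so that $j=6$.

Let $W$ be the group of signed permutations of $E$ if $q$ is odd, and $\mathrm{Sym}(E)$ if $q$ is even. Let $W_1$ be the stabilizer of $e_1$. Put
$$x_E=\begin{cases}(2\,4)(5\,7)\,\delta_1\delta_6&\text{if }\ell=1,\\ (2\,4)(5\,7)(8\ 10)(9\ 11)\,\delta_1\delta_6&\text{if }\ell=2.\end{cases}$$

**Lemma 3.1.** *Let $W$ be embedded in $\mathrm O(V)$, and suppose that*

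1. *$y$ normalizes $W$ and acts on it as $y_0$ does;*
2. *$x^*=x_E^{-1}x$ is non-scalar and centralizes $W_1$;*
3. *$\pi^2\in H$.*

*Then $\langle H,W\rangle$ is an envelope of $H$.*

*Proof.* Put $\sigma_i=y^i\pi^{2^\ell}y^{-i}$ and $L=\langle\sigma_0,\sigma_1,\sigma_2\rangle\le H\cap W$. We first show that $x_E\in L$ and that $L$ is transitive on $\{\pm e_p:p\in E\}$.

Let $\ell=1$. Write $[a,b]$ for the map $e_a\mapsto e_b\mapsto -e_a$. The element $\pi$ acts by $e_3\mapsto e_7\mapsto-e_6\mapsto-e_5\mapsto-e_3$. Hence
$$\sigma_0=[6,3][5,7],\qquad \sigma_1=[4,1][6,7],\qquad \sigma_2=[5,2][4,7].$$
Transitivity is clear. Multiplying out gives
$$(\sigma_0\sigma_2)^2=[2,4][7,5]\,\delta_3\delta_6,\qquad \sigma_0^2\sigma_1^2=\delta_1\delta_3\delta_4\delta_5 .$$
The product of these two elements, in this order, is $x_E$.

Let $\ell=2$. Ignoring signs, $\pi=(3\ 7\ 9\ 8\ 6\ 10\ 11\ 5)$, and
$$\begin{aligned}\sigma_0&=(3\,6)(5\,8)(7\ 10)(9\ 11),\\ \sigma_1&=(1\,4)(6\,9)(8\ 10)(7\ 11),\\ \sigma_2&=(2\,5)(4\,7)(9\ 10)(8\ 11).\end{aligned}$$
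So $L$ is transitive on $E$, and $(\sigma_0\sigma_2)^4$ induces the same permutation as $x_E$. This suffices if $q$ is even.

If $q$ is odd, some element of $L$ induces an 11-cycle, and $\sigma_0^2$ changes exactly eight signs. The even-weight subspace of $\mathbb F_2^{11}$ is irreducible under an 11-cycle, because 2 is a primitive root modulo 11. So $L$ contains all even sign changes. Since $x_E$ and $(\sigma_0\sigma_2)^4$ both have determinant 1, the claim follows.

Thus in both cases $x^*\in H$ and $W=LW_1$. Every $W$-conjugate of $x^*$ is therefore an $L$-conjugate, and lies in $H$. Hence $H$ contains all conjugates of $x^*$ under the group $\langle y\rangle W$. These conjugates generate a non-scalar normal subgroup of $\langle x^*,y,W\rangle=\langle H,W\rangle$. ∎

## 4. Odd characteristic

Let $q$ be odd, let $n\ge10$ be even, and put $m=n-3$.

### 4.1. The generators

Choose $\mu,\nu\in F$ satisfying the following conditions, which we call $(\ast)$:

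- $(\mu^2-1)(\mu-\nu)(\mu+2\nu)\ne0$;
- $\mu$ and $\nu$ together generate the field $F$;
- $\nu\neq0$ if $\ell=0$.

Let $V=\langle f_0,f_1,f_2\rangle\perp\langle e_1,\dots,e_m\rangle$. Here the $e_p$ are orthonormal, $(f_i,f_i)=\mu$, and $(f_i,f_k)=\nu$ for $i\ne k$. Thus $\det V=(\mu-\nu)^2(\mu+2\nu)$. Put
$$c=e_1+f_0,\qquad x=r_c\,x_0\,\delta_j,\qquad y=(f_0\ f_1\ f_2)\,y_0,$$
$$u=\frac1{Q(c)}=\frac2{1+\mu},\qquad D=u\nu .$$
Then $x\in\mathrm{SO}(V)$ is an involution of spinor norm $1+\mu$, and $y\in\Omega(V)$ has order 3.

Put $h=x\cdot yxy^{-1}$ and $U=\langle f_0,f_1,f_2,e_1,e_2,e_4\rangle$. On $U$, the element $x$ acts as $r_cr_{e_2-e_4}$. The element $yxy^{-1}$ acts on $U$ as $r_{yc}$ if $n\ne10,14$, and as $r_{yc}r_{e_4}$ if $n=10,14$.

By Lemma 2.4(i), if $\zeta\ne\pm1$ is an eigenvalue of $h|_U$, then $2+\zeta+\zeta^{-1}$ is a root of
$$P(X)=\begin{cases}X-(D^2+u)&\text{if } n\ne10,14,\\ X^2-(D^2+u+2)X+2D^2&\text{if } n=10,14.\end{cases}$$
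Call $\kappa=2+\zeta+\zeta^{-1}\in\overline F$ *good* if the order of $\zeta$ is not divisible by 4. For example, $0$, $1$ and $3$ are good.

**Proposition 4.1.** *If $(\ast)$ holds and all roots of $P$ are good, then $H\ge\Omega(V)$.*

*Proof.* **Step 1: an envelope.** On the span of the $e_p$ with $p\in Z$, the element $h$ acts as $\pi$. On the orthogonal complement of this span its order divides $2d$ for some odd $d$. This holds on $U$ by hypothesis, and the remaining parts are signed cycles of length 1 or 3. Since $d^2\equiv 1\pmod 8$, we get $\pi^2=h^{2d^2}\in H$.

If $\ell\ne0$, then $G=\langle H,W\rangle$ is an envelope by Lemma 3.1. Condition 2 holds because $x^*$ is a non-trivial isometry fixing $e_p$ for every $p\in E$ except the first.

If $\ell=0$, then $\pi^2=r_{e_{3s-3}}r_{e_{3s-1}}$. The three $y$-translates of this pair of indices are
$$\{3s-3,3s-1\},\qquad\{3s-5,3s\},\qquad\{3s-4,3s-2\}.$$
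The element $x$ fixes $e_{3s-3}$ and $e_{3s}$, and swaps $e_{3s-4}$ with $e_{3s-2}$. So $G=\langle H,r_{e_j}\rangle$ is an envelope by Lemma 2.3.

**Step 2: a reflection subgroup.** All the lines $\langle e_p\rangle$ lie in one $H$-orbit. Let $\Phi$ be the union of the $G$-orbits of the vectors $\pm e_p$ and, if $\ell\ne0$, of the vectors $e_p-e_{p'}$ with $p\neq p'$ in $E$. The reflections with roots in $\Phi$ generate a normal subgroup $R$ of $G$.

The set $\Phi$ contains
$$v=xe_1=(1-u)e_1-uf_0$$
and its $y$-translates, so it spans $V$. Note that
$$(e_1,v)=1-u\ne0,\qquad (v,yv)=u^2\nu. \tag{1}$$

If $\ell\ne0$, the vectors $\pm e_p$ and $e_p-e_{p'}$ with $p,p'\in E$ lie in one component of $\Phi$. This component is invariant under $W$ and $y$. It is invariant under $x$ since $xe_j=-e_j$. So it is all of $\Phi$.

If $\ell=0$, then (1) shows that $e_1$, $xe_1$ and $yxe_1$ lie in one component. This component is invariant under $x$ and $y$, so it contains every $\pm e_p$ and is $G$-invariant. Again it is all of $\Phi$.

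Thus Theorem 2.1 applies to $R$.

**Step 3: cases (b) and (c) do not occur.** The $n-3$ reflections $r_{e_p}$ commute pairwise, and $n-3>(n+2)/2$. This excludes (b).

In case (c), let $\varepsilon_1,\dots,\varepsilon_n$ be the basis. Call the reflections $r_{\varepsilon_i\pm\varepsilon_k}$ *long*, and call $r_{\varepsilon_i+\varepsilon_k}$ and $r_{\varepsilon_i-\varepsilon_k}$ *twins*. A reflection is long exactly when its product with some reflection of $R$ has order 3. Two distinct long reflections are twins exactly when they commute with the same long reflections. So conjugation by $G$ preserves both notions.

The $G$-conjugate reflections $r_{e_1}$ and $r_v$ do not commute, so they are long. Hence all the $r_{e_p}$ are long. Two commuting long reflections are twins or have disjoint index pairs. Call $p$ *single* if the twin of $r_{e_p}$ is not of the form $r_{e_{p'}}$. As $m=n-3$, at most three points are single.

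The reflection $r_v$ commutes with every $r_{e_p}$ except $r_{e_1}$, so 1 is single. Applying $y$, we see that the single points are exactly $1,2,3$. Thus $r_{e_4}$ has a twin $r_{e_p}$ with $p>3$. Conjugating by $x$ shows that 2 is not single, a contradiction.

**Step 4: the field.** We are in case (a). Since $r_{e_j}\in R$, we may rescale $V_0$ so that $e_j\in V_0$. The form is then $F_0$-valued on $V_0$.

By absolute irreducibility, an element normalizing $R$ maps $V_0$ to $\lambda V_0$ for some scalar $\lambda$. For $x$ we have $\lambda\in F_0$, because $xe_j=-e_j$. For $y$ we have $\lambda^2\in F_0$ since $y$ is an isometry, and $\lambda^3\in F_0$ since $y^3=1$.

So $H$ preserves $V_0$, and $e_1,v,yv\in V_0$. By (1), $u$ and $\nu$ lie in $F_0$, whence $F_0=F$. Thus $G\ge\Omega(V)$, and Lemma 2.2 finishes the proof. ∎

Suppose that the proposition applies. If $1+\mu$ is a square, then $x\in\Omega(V)$, so $H=\Omega(V)$.

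If $\det V$ is a non-square, then $-1\in \mathrm{SO}(V)\setminus\Omega(V)$, so one of $\pm x$ lies in $\Omega(V)$. The groups $\langle x,y\rangle$ and $\langle -x,y\rangle$ have the same derived subgroup. So this involution and $y$ generate $\Omega(V)$.

It remains to choose $\mu$ and $\nu$. We use two facts about subfields. Elements of subfields of even index are squares in $F$. The proper subfields of odd index contain fewer than $\frac32q^{1/3}$ elements in total, and there are no such subfields if $q<27$.

### 4.2. Parameters for $n\ne10,14$

By Theorem 1.1 we need only a non-square determinant. For $q=3$ take $(\mu,\nu)=(0,1)$. Then $(\ast)$ holds, $\det V=-1$, and $P=X$.

Let $q\ge5$. At least $(q-3)/2$ elements $D\in F$ make $1-D^2$ a non-square. By the facts above, one of them generates $F$. It is non-zero, so after replacing $D$ by $-D$ if necessary we have $1-D+D^2\ne0$. Put
$$\mu=\frac{1+D^2}{1-D^2},\qquad \nu=\frac{D}{1-D^2}.$$
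Then $u=1-D^2$ and $u\nu=D$, and
$$\mu-\nu=\frac{1-D+D^2}{1-D^2},\qquad \mu+2\nu=\frac{(1+D)^2}{1-D^2}.$$
So $(\ast)$ holds, $\det V$ is a non-square, and $P=X-1$.

### 4.3. Parameters for $n=10,14$

Here $\ell\ne0$. Let $\chi$ be the quadratic character of $F$, and let $\epsilon=\pm1$ be the required value of $\chi(\det V)$.

First take $\nu=0$, so that $P=X(X-2-u)$. We claim that $2+u$ is good if $\chi(\mu(\mu+2))=-1$. In that case $4-u^2=u^2\mu(\mu+2)$ is a non-square. Let $\zeta$ be a root of $X^2-uX+1$. If $q\equiv1\pmod 4$ then $\zeta^{q+1}=1$, and if $q\equiv3\pmod4$ then $\zeta^{q-1}=1$. This proves the claim.

It therefore suffices to find a generator $\mu\ne\pm1$ of the field $F$ with
$$\chi(\mu)=\epsilon,\qquad\chi(\mu+2)=-\epsilon,\qquad\text{and}\quad \chi(\mu+1)=1\ \text{ if }\epsilon=1. \tag{2}$$

Let $M$ be the number of $\mu$ with $\chi(\mu)=\epsilon$, $\chi(\mu+1)=1$ and $\chi(\mu+2)=-\epsilon$. We have
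$$\sum_{\mu\in F}(1+\epsilon\chi(\mu))(1+\chi(\mu+1))(1-\epsilon\chi(\mu+2))=q+1-\sum_{\mu\in F}\chi\big(\mu(\mu+1)(\mu+2)\big).$$
The terms $\mu=0,-1,-2$ contribute at most 12 to the left side. Hasse's bound gives
$$8M\ge(\sqrt q-1)^2-12 .$$
This provides a suitable $\mu$ in the following cases.

- If $q\ge31$ is prime, then $M\ge2$, so we can avoid $\mu=1$.
- If $q\in\{25,27,49\}$, then $M\ge1$. Every counted $\mu$ generates $F$, since it lies neither in $\{0,-1,-2\}$ nor in a subfield of even index.
- If $q\ge81$ is not prime, then $M>\frac32q^{1/3}$.

For the remaining fields take $(\mu,\nu)$ from the table, where $i^2=-1$ in $\mathbb F_9$.

| $q$ | $\epsilon=1$ | $\epsilon=-1$ |
|---|---|---|
| 3, 7 | $(0,\ 1/2)$ | $(0,\ -1/2)$ |
| 5 | $(3,-1)$ | $(2,0)$ |
| 9 | $(i-1,\ i)$ | $(1+i,\ 0)$ |
| 11 | $(4,0)$ | $(2,0)$ |
| 13 | $(3,0)$ | $(2,0)$ |
| 17 | $(8,0)$ | $(7,0)$ |
| 19, 29 | $(6,0)$ | $(2,0)$ |
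| 23 | $(3,0)$ | $(7,0)$ |

Every entry satisfies $(\ast)$ and $\chi(\mu+2\nu)=\epsilon$, and has $1+\mu$ a square when $\epsilon=1$. The entries with $\nu=0$ satisfy (2). For the others we check the roots of $P$ directly.

- For $q=3,7$, the polynomial $P=X^2-5X+2$ is irreducible. If $\kappa$ is a root, the norm of $\kappa(\kappa-4)$ is $P(0)P(4)=-4$, a non-square. So $\zeta\notin\mathbb F_{q^2}$ and $\zeta^{q^2+1}=1$. Hence $\kappa$ is good.
- For $q=5$, we have $P=(X-1)(X-3)$.
- For $q=9$, we have $P=(X+i)^2$. Then $\zeta+\zeta^{-1}=1-i$ is a root of $X^2+X-1$, so $\zeta^5=1$.

This proves Theorem A for odd $q$.

## 5. Characteristic two

Let $q$ be even, and write $m=2k+1$.

### 5.1. The generators

Add to the tail a triple of points $\{a_0,a_1,a_2\}$, and in some cases a second triple $\{b_0,b_1,b_2\}$. Call the tail and these triples *blocks*.

Let $A$ be the space of vectors $v=\sum v_pe_p$ whose coordinates sum to zero on each block. Give it the form $Q(v)=\sum_{\{p,p'\}}v_pv_{p'}$, summed over pairs of distinct points. The polar form on $A$ is $\sum v_pw_p$. It is non-degenerate, because the blocks have odd size.

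Let $V=A\oplus\langle c_1,c_2,\dots\rangle$, where
$$Q(c_i)=\theta_i\in F^\times,\qquad (c_i,c_{i'})=0,\qquad (c_i,v)=\sum_{p\in S_i}v_p\quad(v\in A).$$
We use three choices of the sets $S_i$, called *heads*. Head I has only the first triple. Head III is used only for $q=2$.

| Head | $S_1,S_2,\dots$ | $n=\dim V$ |
|---|---|---|
| I | $\{a_0,1\},\ \{a_1,1\}$ | $m+3$ |
| II | $\{a_0\},\ \{a_1,b_0,1\}$ | $m+5$ |
| III | $\{a_0\},\ \{a_1,1\},\ \{a_0,b_0\},\ \{a_1,b_1\}$ | $m+7$ |

A permutation $g$ that preserves each block acts naturally on $A$. Extend this action to $V$ by
$$gc_i=c_i+\sum_{p\in S_i}(e_p+e_{g(p)}). \tag{3}$$
A transposition $(p\ p')$ then acts as $r_{e_p+e_{p'}}$, so the action is by isometries. Put
$$x=x_0\prod_i r_{c_i},\qquad y=y_0\,(a_0\,a_1\,a_2)(b_0\,b_1\,b_2),$$
omitting the last cycle for head I.

Let $\mathcal C$ consist of the $c_i$ and the roots $e_p+e_{p'}$ of the transpositions of $x_0$. It is a linearly independent, pairwise orthogonal set of even size, and $x=\prod_{c\in\mathcal C}r_c$. We show next that $V$ is non-degenerate. It follows that $x$ and $y$ are elements of $\Omega(V)$ of orders 2 and 3.

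### 5.2. The type of $V$

The Arf invariant is $\sum Q(v_i)Q(w_i)$, taken over a symplectic basis $v_i,w_i$. Its absolute trace determines the type of the form. The tail part of $A$ has the symplectic basis $e_1+\dots+e_{2i}$, $e_{2i}+e_{2i+1}$ for $1\le i\le k$, so it contributes $\binom{k+1}2$. Each added triple contributes 1.

Let $\omega_p$ be the sum of the $e_{p'}$ over the points $p'\neq p$ in the block of $p$. The vectors $c_i'=c_i+\sum_{p\in S_i}\omega_p$ form a basis of $A^\perp$.

The value $Q(c_i')$ is $\theta_i$, plus the number of added triples meeting $S_i$, plus $k$ if $1\in S_i$. The value $(c_i',c_{i'}')$ is the number of added triples that $S_i$ and $S_{i'}$ meet in different points.

So $c_1',c_2'$ is a symplectic basis of $A^\perp$ for heads I and II. For head III it is completed by the pair $c_1'+c_3'$, $c_2'+c_4'$. Hence $V$ is non-degenerate, and
$$\operatorname{Arf}V=\binom{k+1}2+\begin{cases}1+(\theta_1+1+k)(\theta_2+1+k)&\text{for head I},\\ (\theta_1+1)(\theta_2+k)&\text{for head II},\\ 1+k&\text{for head III}.\end{cases}$$

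**Choices for $q\ge4$.** Use head I if $n\equiv2,4\pmod6$, and head II if $n\equiv0\pmod6$. Let $\theta_1$ generate the field $F$. For head II require also that $\theta_2\ne1+\theta_1$.

The Arf invariant is a non-constant affine function of $\theta_2$. So each trace value is attained by $q/2$ elements $\theta_2\in F$. This gives both types, except possibly for head II with $q=4$. There the allowed values $\theta_2=1$ and $\theta_2=\theta_1$ give invariants differing by $(\theta_1+1)^2$, which has trace 1. So both types occur in that case too.

**Choices for $q=2$.** All the $\theta_i$ equal 1. Head I gives $\operatorname{Arf}V=\binom{n/2}2$ for every even $n\ge10$. Heads II and III give $\binom{n/2-2}{2}$, which has the opposite parity. For this second type, use head II if $n\equiv0,4\pmod6$, and head III if $n\equiv2\pmod 6$.

These choices cover every $n$, $q$ and type. They have $m\ge7$, except for $\Omega_{10}^-(2)$, which we treat in §5.5. They have $\ell\neq0$, except for head I with $q=2$ and $6\mid n$.

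### 5.3. An envelope

Write $t_i=e_{3i-1}+e_{3i+1}$ and $t=t_1$. Using (3), we list the members of $\mathcal C$ that are not orthogonal to each $yc_i$. All the non-zero products equal 1.

| Head | $yc_1$ | $yc_2$ | $yc_3$ | $yc_4$ |
|---|---|---|---|---|
| I | $t$ | $c_1,\ t$ | | |
| II | $c_1,\ c_2$ | $c_2,\ t$ | | |
| III | $c_1,c_2,c_3,c_4$ | $c_4,\ t$ | $c_1,\ c_2$ | $c_2$ |

The element $h=x\cdot yxy^{-1}$ is the commuting product of
$$h_*=r_t\prod_i r_{c_i}\cdot\prod_i r_{yc_i}$$
and the cycles of $x_0x_0'$ other than $(2\ 4)$.

Apply Lemma 2.4 to $h_*$. For heads I and II, the matrix $N$ has size 2. Its determinant is $1/(\theta_1^2\theta_2)$ for head I and $(1+\theta_1+\theta_2)/(\theta_1\theta_2)^2$ for head II, and both are non-zero. For head III,
$$N=\begin{pmatrix}0&1&0&1\\1&0&0&0\\0&0&0&1\\1&0&1&1\end{pmatrix},$$
with characteristic polynomial $X^4+X^3+X^2+X+1$.

So the order of $h_*$ is never divisible by 4. As in Section 4, it follows that $\pi^2\in H$.

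If $\ell\ne0$, then $G=\langle H,\mathrm{Sym}(E)\rangle$ is an envelope by Lemma 3.1. Condition 2 holds because the roots occurring in $x^*$ are orthogonal to those of the transpositions in $W_1$.

Now let $\ell=0$. Then $q=2$, the head is I, and $s\ge3$ is odd. The roots $c_1,yc_2,t,yc_1$ form a path and are orthogonal to $c_2$. So $h_*$ is the commuting product of $r_{c_2}$ and a Coxeter element of type $A_4$, which has order 5. Hence
$$h^{15}=r_{c_2}\cdot(3s-3,\ 3s-1).$$

We claim that $H$ contains a 3-cycle on $\{3s-6,3s-4,3s-2\}$. If $s=3$, take $h^{10}$. If $s\ge5$, put $\gamma=yh^{15}y^{-1}$. Then
$$\gamma=r_{yc_2}\cdot(3s-5,\ 3s),\qquad x\gamma x=r_{yc_2+c_1+t}\cdot(3s-7,\ 3s).$$
The reflections $r_{yc_2}$ and $r_{yc_2+c_1+t}$ commute with each other and with both transpositions. So $(\gamma\cdot x\gamma x)^2$ is a 3-cycle on $\{3s-7,3s-5,3s\}$. Conjugating by $y$ proves the claim.

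Thus $r_\alpha r_\beta\in H$ for $\alpha=t_{s-1}$ and $\beta=yt_{s-2}$. The element $x$ fixes $\alpha$, $y\alpha$ and $y^2\beta$. By Lemma 2.3, $G=\langle H,r_{t_{s-1}}\rangle$ is an envelope.

### 5.4. The envelope contains $\Omega(V)$

**Step 1: $G$ contains $r_c$ for every $c\in\mathcal C$.** In characteristic 2, the product of two reflections with non-orthogonal roots has odd order. This gives the following rule.

> Suppose that $G$ contains $r_\alpha$ and a product $g$ of reflections with pairwise orthogonal roots. If exactly one of these roots, $c$, is not orthogonal to $\alpha$, then $r_c\in G$.

Indeed $(r_\alpha g)^2=(r_\alpha r_c)^2$, and this element generates $\langle r_\alpha r_c\rangle$.

We take for $g$ the product of those $r_c$, $c\in\mathcal C$, not yet known to lie in $G$. This product lies in $G$ because $x$ does. At the start we know the transpositions of $x_0$ inside $E$ if $\ell\neq0$, and $r_{t_{s-1}}$ if $\ell=0$.

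The root $y^{-1}t_{i+1}$ yields $t_i$. So by descending induction $G$ contains all the transpositions of $x_0$. We then continue as follows.

- *Head II.* The root $y^{-1}t$ yields $c_2$, and only $c_1$ remains.
- *Head III.* The roots $y^{-1}t$, $yc_2$, $y^{-1}c_4$ yield $c_2,c_4,c_1$ in turn, and only $c_3$ remains.
- *Head I.* The group $G$ contains $r_{c_1}r_{c_2}r_{yc_1}r_{yc_2}$. An odd power of this element is $r_{c_2}r_{yc_1}$. Applying the rule to this product with $\alpha=t$ gives $r_{yc_1}\in G$. Hence $r_{c_1},r_{c_2}\in G$.

Put $\Phi=\mathcal C\cup y\mathcal C\cup y^2\mathcal C$. Then $R=\langle r_\alpha:\alpha\in\Phi\rangle\le G$.

**Step 2: $\Phi$ is connected.** The root $t_i$ is joined to $y^{-1}t_{i+1}$. If $\ell=2$, the root $e_{3s}+e_{3s+2}$ is joined to $yt_s$. Together with the table in §5.3, this shows that $\langle y\rangle$ is transitive on the components of $\Phi$.

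The roots $c_1$ and $yc_1$ lie in the same component. They are adjacent for heads II and III, and are joined by the path $c_1,yc_2,t,yc_1$ for head I. So there is only one component.

**Step 3: $\Phi$ spans $V$.** Each 3-cycle of $y$ supports a plane of $A$. These planes and $\mathcal C$ together span $V$.

Say that $c_i$ *meets* the points of $S_i$, and that $e_p+e_{p'}$ meets $p$ and $p'$. For $c\in\mathcal C$, the vector $c+yc$ is a sum of terms $e_p+e_{y(p)}$, one for each 3-cycle met by $c$. Such a term and its $y$-image span the corresponding plane. So if $\langle\Phi\rangle$ contains all but one of the planes met by $c$, it contains the last one.

The plane on $\{a_0,a_1,a_2\}$ is obtained from $c_1$ for heads II and III, and from $(1+y)(c_1+c_2)$ for head I. For heads I and III, the other $c_i$ and then $t_1,t_2,\dots$ give all the remaining planes. For head II we have $\ell\ne0$, and we use $t_s,t_{s-1},\dots,t_1,c_2$ in this order.

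**Step 4: identification of $R$.** Theorem 2.1 now applies to $R$.

Let $q\ge4$. For head I, the element $r_tr_{yc_1}$ has trace $\theta_1^{-1}$. For head II, the element $r_{c_1}r_{yc_1}$ has trace $\theta_1^{-2}$. Each of these traces generates $F$. This excludes (b), and forces $F_0=F$ in (a).

Let $q=2$. We need only exclude (b). In a symmetric group, a transposition commutes with at least one of any three disjoint transpositions. But $\Phi$ contains a root joined to three distinct, pairwise orthogonal roots:

| Head | Root | Three neighbours |
|---|---|---|
| I | $t$ | $yc_1,\ yc_2,\ y^{-1}t_2$ |
| II | $c_2$ | $yc_1,\ yc_2,\ y^{-1}t$ |
| III | $yc_1$ | $c_1,\ c_2,\ c_3$ |

Thus $G\ge\Omega(V)$ in every case. By Lemma 2.2, $H=\Omega(V)$.

### 5.5. The group $\Omega_{10}^-(2)$

Use head II with $m=5$, so that $x_0=(2\,4)(3\,5)$ and $y_0=(1\,2\,3)$. By §5.2 the space $V$ has minus type. We have
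$$xy=r_{c_2}\cdot(b_0\,b_1\,b_2)\cdot r_{c_1}(a_0\,a_1\,a_2)\cdot(1\,4\,2\,5\,3).$$
This is $r_{c_2}$ times the product, in order, of the reflections in the following three lists of roots:

- $e_{b_0}+e_{b_1},\ \ e_{b_1}+e_{b_2}$;
- $e_{a_1}+e_{a_2},\ \ e_{a_2}+e_{a_0}+c_1,\ \ c_1$;
- $e_1+e_4,\ \ e_4+e_2,\ \ e_2+e_5,\ \ e_5+e_3$.

These ten roots form a basis of $V$. Their graph is a tree with centre $c_2$ and arms of lengths $2,3,4$, and $xy$ is a Coxeter element of this tree. Writing $[d]=1+X+\dots+X^{d-1}$, its characteristic polynomial is
$$(X+1)[3][4][5]-X\big([2][4][5]+[3][3][5]+[3][4][4]\big).$$
Modulo 2 this is $X^{10}+X^9+X^5+X+1$. Its product with $X^{10}+X^7+X^5+X^3+1$ is the 33rd cyclotomic polynomial modulo 2. So $xy$ has order 33.

The only maximal subgroups of $\Omega_{10}^-(2)$ with an element of order 33 are the groups $\mathrm{GU}_5(2)$ [2]. For such a subgroup, $Q(v)=\eta(v,v)$ with $\eta$ an invariant Hermitian form. An involution $g$ in it satisfies
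$$Q(v+gv)=\eta(v,gv)+\eta(gv,v)=0$$
for all $v$. But $(1+x)V$ contains the non-singular vector $c_1$. Hence $H=\Omega_{10}^-(2)$.

This completes the proof of Theorem A. ∎

## 6. Proofs of Theorems B and C

*Proof of Theorem B.* The statement holds for the alternating, sporadic and exceptional groups by [9, 19, 8].

For classical groups other than $\mathrm P\Omega_n^\pm(q)$ with $n\ge10$ even, it holds by [7] and [10]–[16]. These results are collected in the introduction of [16], which credits the two 8-dimensional exceptions to Vsemirnov. To compare the lists, note that $\mathrm{PSL}_2(9)\cong A_6$, $\mathrm{PSL}_4(2)\cong A_8$ and $\mathrm{PSU}_4(2)\cong\mathrm{PSp}_4(3)$.

Theorem A covers the remaining groups. ∎

*Proof of Theorem C.* We need only consider the groups listed in Theorem B. King [5, §§1–2] shows that $\mathrm{PSU}_3(3)$ is $(2,7)$-generated; its order is not divisible by 5. He also proves or records the $(2,5)$-generation of every other listed group except $\mathrm P\Omega_8^+(3)$. For $M_{11}$, $M_{23}$, $\mathrm{PSL}_3(4)$, $\mathrm{PSU}_3(5)$ and $\mathrm{PSU}_4(3)$, this is a GAP computation reported there.

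It remains to treat $\mathrm P\Omega_8^+(3)$. Let $V=\mathbb F_3^8$, with orthonormal basis $e_1,\dots,e_8$. Put $y=(1\,2\,3\,4\,5)$. Let $x$ be the product of the reflections in the pairwise orthogonal roots
$$c_1=e_1+e_3+e_6+e_7,\qquad c_2=e_3-e_7,\qquad c_3=e_2-e_8,\qquad c_4=e_4 .$$
The product of their norms is a square, so $H=\langle x,y\rangle\le\Omega_8^+(3)$.

The element $y$ acts irreducibly on the 4-space $A=(1-y)V$, and trivially on $A^\perp$. So for any $H$-invariant subspace, either it or its orthogonal complement contains $A$. Now $(1-x)A=\langle c_1,\dots,c_4\rangle$, and this space meets $A$ trivially. Hence $H$ is irreducible.

Apply Lemma 2.4 to $x\cdot yxy^{-1}$. One finds
$$N=\begin{pmatrix}0&0&-1&0\\0&-1&-1&0\\1&-1&1&0\\0&0&0&0\end{pmatrix},$$
with characteristic polynomial $X(X^3-X+1)$. A root $\kappa$ of the cubic generates $\mathbb F_{27}$, and $\kappa(\kappa-4)$ has norm 1, so it is a square. Thus $x\cdot yxy^{-1}$ has an eigenvalue in $\mathbb F_{27}\setminus\mathbb F_3$, and 13 divides $|H|$.

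By [2], a maximal subgroup of $\Omega_8^+(3)$ of order divisible by 13 is either reducible or is $2\cdot\Omega_7(3)$ acting on its spin module. An element of order 5 in $\Omega_7(3)$ has eigenvalues $\xi^{\pm1},\xi^{\pm2},1,1,1$, where $\xi$ is a primitive fifth root of unity. Its lift of order 5 has the eigenvalues $\xi^{(\pm1\pm2)/2}\neq1$ on the spin module, with exponents read modulo 5.

Since $y$ has non-zero fixed vectors, $H$ lies in no such subgroup. Therefore $H=\Omega_8^+(3)$, and $\mathrm P\Omega_8^+(3)$ is $(2,5)$-generated. ∎
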